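\documentclass{article}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Pf}{\noindent\underline{\sl Pf}\\ \indent}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Collapsed limits with integral curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that limits of manifolds with Ricci curvature bounded below and bounded average $L^p$ curvature, $p\ge2$, have a unique tangent cone of the form $\RR^k/K$ outside a set of vanishing codimension-$2p$ measure.
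The dimension is arbitrary and no lower volume bound is assumed.
If the average $L^2$ curvature tends to zero, the limit is a quotient of $\RR^n$ by a closed group of isometries, and is a flat orbifold when compact.
We also obtain uniqueness of asymptotic cones under an integral decay condition.
\end{abstract}

\section{Introduction}

A Ricci limit space $(X,d,x,m)$ is a pointed measured Gromov-Hausdorff limit of complete connected $n$-manifolds $(M_i,x_i)$ with
\[
\Ric\;\ge\;-(n-1),\qquad\qquad m_i\;=\;\frac{\Vol}{\Vol B(x_i,1)}.
\]
It is called collapsed if $\Vol B(x_i,1)\to0$.
Tangent cones of noncollapsed limits are metric cones \cite{CC2}.
In the collapsed case they need be neither conical nor unique \cite{CC2}, and their Hausdorff dimension need not be an integer \cite{PW}.

Without collapsing, integral bounds on the curvature tensor are known to force flat quotient singularities.
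An $L^{n/2}$ bound makes limits of Einstein manifolds into orbifolds \cite{And1} \cite{BKN}, and Cheeger-Colding-Tian \cite{CCT} and Cheeger \cite{Ch} developed the corresponding theory in codimension $2p$ for $L^p$ bounds.
Chen-Donaldson \cite{CD} rederived and extended these results from a rigidity theorem for flat singular spaces.
See \cite{JN} and \cite{Qian} for later advances, all of which keep the lower volume bound.

With collapsing, the available theory needs an exponent of at least $n/2$; see \cite{Yang} \cite{DPW}, and \cite{And2} \cite{CT} for Einstein 4-manifolds.
Cheeger-Tian \cite{CT} raised the problem of extending their theory to higher dimensions, but the pointwise estimate they conjectured is false there \cite{GJ}.
This leaves the question of what an $L^2$ bound says about a collapsed limit when $n>4$.
We answer it at the level of the metric.
Let $\mathfrak{M}^n(p,\Lambda)$ be the set of complete pointed $n$-manifolds $(M,x)$ with
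\begin{itemize}
\item[{\it i})] the lower bound $\Ric\ge-(n-1)$, and
\item[{\it ii})] the averaged curvature bound $\int_{B(x,2)}|\Rm|^p\,d\Vol\le\Lambda\Vol B(x,1)$.
\end{itemize}
Codimension in a collapsed space is measured with $m$. For $A\subset X$ put
\[
\mathcal{H}_{-s}(A)\;=\;\lim_{\delta\to0}\,\inf\Big\{\sum_j r_j^{-s}\,m(B(y_j,r_j))\;:\;A\subset\bigcup_jB(y_j,r_j),\;\;r_j<\delta\Big\}.
\]

\begin{theorem}\label{ThmMain}
Let $p\ge2$, and let $(X,d,x,m)$ be a limit of manifolds in $\mathfrak{M}^n(p,\Lambda)$.
There is a set $Z$ with $\mathcal{H}_{-2p}(Z)=0$ so that at each point of $B(x,1)\setminus Z$ the tangent cone is unique, and is isometric to $\RR^k/K$ for some $k\le n$ and some compact group $K\subset O(k)$.
If $p<n/2$ then $Z$ has zero $(n-2p)$-dimensional Hausdorff measure, and if $p\ge n/2$ then $Z$ is empty.
\end{theorem}

Tangent cones are regarded here as pointed metric spaces.
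Exceptional sets occur in every integer codimension $l$ with $2p<l\le n$, as one sees by smoothing the product of $\RR^{n-l}$ with the cone over a small round $(l-1)$-sphere.

The theorem rests on a rigidity result.
Call a sequence $(M_i,x_i)$ of complete $n$-manifolds with $\Ric\ge-(n-1)$ {\it weakly flat} if, for every $R<\infty$,
\begin{equation}\label{EqnWeaklyFlat}
\sup_i\int_{B(x_i,R)}|\Rm|^2\,dm_i\;<\;\infty\qquad\text{and}\qquad\int_{B(x_i,R)}|\Rm|\,dm_i\;\to\;0.
\end{equation}
This holds in particular if the $L^2$ integrals tend to zero.

\begin{theorem}\label{ThmRigidity}
Every pointed Gromov-Hausdorff limit of a weakly flat sequence is isometric to $\RR^n/H$ for some closed subgroup $H\subset\Isom(\RR^n)$.
\end{theorem}

\begin{corollary}\label{CorClosed}
Given $n$, $D$, and $\epsilon>0$, there is a $\delta>0$ so that any closed $n$-manifold with
\[
\Ric\ge-(n-1),\qquad\diam M\le D,\qquad\int_M|\Rm|^2\le\delta\Vol M
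\]
lies within Gromov-Hausdorff distance $\epsilon$ of a compact flat orbifold of dimension at most $n$.
\end{corollary}

Since every compact flat orbifold is a limit of closed flat manifolds \cite{BDP}, no smaller class of models will serve in all dimensions.
We also obtain a statement at infinity.

\begin{theorem}\label{ThmInfinity}
Let $M^n$ be complete and noncompact with $\Ric\ge0$. Assume that as $r\to\infty$
\[
\frac{r^4}{\Vol B(x,r)}\int_{B(x,r)}|\Rm|^2\;=\;O(1),\qquad\frac{r^2}{\Vol B(x,r)}\int_{B(x,r)}|\Rm|\;=\;o(1).
\]
Then $M$ has a unique asymptotic cone, and it has the form $\RR^k/K$ as above.
The assumptions hold whenever $\int_M|\Rm|^2<\infty$ and $\liminf r^{-4}\Vol B(x,r)>0$.
\end{theorem}

{\bf Remark}. The conclusion of theorem \ref{ThmRigidity} cannot be upgraded to a pointwise curvature bound.
The crepant resolution of $T^6/\mathbb{Z}_3$ has Ricci-flat metrics that approach the flat orbifold with $\int|\Rm|^2\to0$.
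Shrinking them slowly and multiplying by $\RR$ gives a weakly flat sequence that converges to $\RR$, while curvature blows up on every ball.

{\bf Remark}. For this reason we use no $\epsilon$-regularity, and work directly with the exponential map.
The horizontal vector fields on the frame bundle commute up to curvature, and we show in effect that their flows commute in the limit.
The idea of passing from vector fields to flows by expanding heat-smoothed functions in power series is Nelson's method of analytic vectors \cite{Nel}.
We do not determine which groups $H$ occur, or whether exponents $p<2$ can be allowed.

{\bf Organization}. In section \ref{SectionHeat} we show that heat flow and covariant differentiation commute in the limit.
In section \ref{SectionExp} we deduce that the exponential map carries the heat flow of $M_i$ to that of $\RR^n$.
Theorem \ref{ThmRigidity} and its corollary are proved in section \ref{SectionQuotients}, and theorems \ref{ThmMain} and \ref{ThmInfinity} in section \ref{SectionCones}.

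\section{Heat flow on tensors}\label{SectionHeat}

Until section \ref{SectionCones} we fix a weakly flat sequence, and often drop the index $i$.
Integrals, the norm $\|\cdot\|$, and the pairing $\langle\cdot,\cdot\rangle$ refer to $L^2(m_i)$.
Tensors are covariant, the new slot of $\nabla T$ comes first, and $\Div$ is minus the adjoint of $\nabla$.
We write $\triangle=\tr\nabla^2$ and $P_t=e^{t\triangle}$, on tensors of every rank.
The following facts use only the lower Ricci bound.

\begin{proposition}[Standard estimates]
For tensor fields $T$ and $t>0$,
\begin{gather}
\|P_tT\|\le\|T\|,\qquad\|\nabla P_tT\|\le t^{-\frac12}\|T\|,\qquad\|\triangle^jP_tT\|\le(j/t)^j\|T\|,\label{IneqSpectral}\\
\|P_tT-T\|\le t^{\frac12}\|\nabla T\|,\qquad\sup|P_tT|\le\sup|T|.\label{IneqSup}
\end{gather}
For functions $h$ and $t\le1$,
\begin{equation}\label{IneqLip}
\Lip(P_th)\le C(n)\,t^{-\frac12}\sup|h|,\qquad|P_th-h|\le C(n)\,t^{\frac12}\Lip h.
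\end{equation}
For $t\le1$ and $0<\epsilon<1$, the scalar heat kernel satisfies
\begin{equation}\label{IneqGaussian}
C^{-1}e^{-\frac{d(y,z)^2}{(4-\epsilon)t}}\;\le\;m_i(B(y,\sqrt t))\,p_t(y,z)\;\le\;Ce^{-\frac{d(y,z)^2}{(4+\epsilon)t}},\qquad C=C(n,\epsilon).
\end{equation}
For each $R\ge1$ there is a smooth $\phi_R:M_i\to[0,1]$, equal to $1$ on $B(x_i,R)$ and supported in $B(x_i,R+2)$, with $|\nabla\phi_R|+|\triangle\phi_R|\le C(n)$.
\end{proposition}
\Pf The $L^2$ estimates come from the spectral theorem, and the supremum estimate from the inequality $|P_tT|\le P_t|T|$ of \cite{HSU}.
The bounds (\ref{IneqGaussian}) go back to \cite{LY}, and appear in this form in \cite{JLZ}.
They imply the second part of (\ref{IneqLip}); the first is in \cite{BL}.
Cheeger-Colding \cite{CC1} construct cutoff functions for $B(y,1)\subset B(y,2)$ with bounded gradient and Laplacian.
Sum these over a maximal $1$-separated subset of $B(x_i,R)$, and compose with a smooth function that vanishes at $0$ and equals $1$ on $[1,\infty)$. This gives $\phi_R$.
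\qed

Two applications of the Ricci identity give
\begin{equation}\label{EqnCommutator}
\triangle\nabla T-\nabla\triangle T\;=\;\Div(\Rm*T)+\Rm*\nabla T.
\end{equation}
The next estimate explains the exponent $2$ in (\ref{EqnWeaklyFlat}). Notice that no Sobolev constant enters.

\begin{lemma}[$L^4$ bounds on gradients]\label{LemmaL4}
If $T$ is smooth with $|T|\le a$, and $\phi\ge0$ is smooth with compact support, then
\[
\int\phi^2\left(|\nabla^2T|^2+a^{-2}|\nabla T|^4\right)\;\le\;C\int\left(\phi^2|\triangle T|^2+|\nabla\phi|^2|\nabla T|^2+a^2\phi^2|\Rm|^2\right),
\]
where $C$ depends only on $n$ and the rank of $T$.
\end{lemma}
\Pf Put $I=\int\phi^2|\nabla^2T|^2$, $J=\int|\nabla\phi|^2|\nabla T|^2$, and $Q=\int\phi^2|\nabla T|^4$. Then
\[
Q\;=\;-\left\langle T,\Div(\phi^2|\nabla T|^2\nabla T)\right\rangle\;\le\;Ca\,Q^{\frac12}(I+J)^{\frac12},
\]
so $Q\le Ca^2(I+J)$. Pairing (\ref{EqnCommutator}) with $\phi^2\nabla T$ and integrating by parts,
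\[
I\;\le\;C(IJ)^{\frac12}+C\big(\|\phi\triangle T\|+a\|\phi\Rm\|\big)(I+J)^{\frac12}+C\|\phi\Rm\|\,Q^{\frac12}.
\]
Insert the bound for $Q$ and absorb $I$ on the left.
\qed

We now work with sequences $T=(T_i)$, where the $T_i$ are tensor fields of one fixed rank on the $M_i$ and $\sup_i\|T_i\|<\infty$.
Put $\|T\|_*=\limsup_i\|T_i\|$, and write $T\approx T'$ when $\|T-T'\|_*=0$.
A {\it test sequence} is a sequence of Lipschitz fields $S_i$ so that, for some $A$ independent of $i$,
\[
\operatorname{supp}S_i\subset B(x_i,A),\qquad|S_i|\le A,\qquad\|\nabla S_i\|\le A.
\]
A sequence is {\it tame} if it is a $\|\cdot\|_*$-limit of test sequences.
If $T$ is tame and $\langle T_i,S_i\rangle\to0$ for every test sequence $S$, then $T\approx0$, because $\|T_i\|^2=\langle T_i,T_i-S_i\rangle+\langle T_i,S_i\rangle$.

\begin{lemma}[Tameness]\label{LemmaTame}
Let $T$ be a test sequence. The following hold uniformly in $i$, and uniformly for $t$ in compact subsets of $(0,\infty)$:
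\begin{itemize}
\item[{\it a})] the integral of $|P_tT|^2+|\nabla P_tT|^2$ outside $B(x_i,R)$ tends to $0$ as $R\to\infty$;
\item[{\it b})] for each $R$, the field $\nabla P_tT$ is bounded in $L^4$ and in $W^{1,2}$ on $B(x_i,R)$.
\end{itemize}
If $T$ is any tame sequence and $t>0$, then $P_tT$, $\nabla P_tT$, and $\triangle P_tT$ are tame.
\end{lemma}
\Pf Let $u=P_tT$, with $T$ supported in $B(x_i,A)$.
Put $L=R-A$, and let $\chi$ be a $(1/L)$-Lipschitz function with values in $[0,1]$ that is $0$ on $B(x_i,A)$ and $1$ outside $B(x_i,R)$.
Integration by parts gives
\[
\frac{d}{dt}\|\chi u\|^2\le2L^{-2}\|u\|^2,\qquad\|\chi\nabla u\|^2\le\|\chi u\|\,\|\triangle u\|+2L^{-1}\|u\|\,\|\nabla u\|.
\]
Since $\chi T=0$, part ({\it a}) follows from (\ref{IneqSpectral}).
Part ({\it b}) is lemma \ref{LemmaL4} with $\phi=\phi_R$, together with (\ref{EqnWeaklyFlat})--(\ref{IneqSup}).

By (\ref{IneqSpectral}) it is enough to prove the last statement for test sequences.
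By ({\it a}), $u$ and $\nabla u$ are approximated by $\phi_Ru$ and $V=\phi_R\nabla u$. The first of these is a test sequence.
By ({\it b}) so is the truncation $V^N=V\min(1,N/|V|)$, and $\|V-V^N\|^2\le N^{-2}\int|V|^4$.
Finally, $\triangle P_tT$ is the limit of difference quotients in $t$, uniformly in $i$.
\qed

\begin{proposition}[Commutation]\label{PropCommute}
If $T$ is tame and $s,t>0$, then $\nabla P_{t+s}T\approx P_s\nabla P_tT$.
\end{proposition}
\Pf We can assume $T$ is a test sequence. Let $S$ be a test sequence of rank one higher, and fix $b>0$.
For $0\le\tau\le s$ put
\[
u=P_{t+\tau}T,\qquad v=P_{b+s-\tau}S,\qquad I(\tau)=\langle\nabla u,\phi v\rangle,\qquad\phi=\phi_R.
\]
Differentiating and moving the Laplacian off $v$,
\[
I'(\tau)\;=\;\left\langle\nabla\triangle u-\triangle\nabla u,\;\phi v\right\rangle+\left\langle\nabla u,\;2\nabla_{\nabla\phi}v+(\triangle\phi)v\right\rangle.
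\]
By (\ref{EqnCommutator}) the first term is bounded by
\[
C\int_{B(x_i,R+2)}|\Rm|\,\big(|u|\,|\nabla(\phi v)|+|\nabla u|\,|v|\big).
\]
The factor in parentheses is bounded in $L^4$, by lemma \ref{LemmaTame}({\it b}) and (\ref{IneqSup}).
Interpolating in (\ref{EqnWeaklyFlat}) shows $\Rm\to0$ in $L^{4/3}$ on this ball.
So for fixed $R$ the first term tends to $0$ as $i\to\infty$, uniformly in $\tau$.

The second term is an integral over the complement of $B(x_i,R)$.
By lemma \ref{LemmaTame}({\it a}) it is uniformly small when $R$ is large, and so is the error made by deleting $\phi$ from $I(0)$ and $I(s)$.
Letting $i\to\infty$ and then $R\to\infty$, we find
\[
\langle W,P_bS\rangle\to0,\qquad\text{where}\quad W=\nabla P_{t+s}T-P_s\nabla P_tT.
\]
Sending $b\to0$ and using (\ref{IneqSup}) gives $\langle W,S\rangle\to0$. Since $W$ is tame, $W\approx0$.
\qed

The higher covariant derivatives of $P_tf$ need not be bounded. The proposition supplies substitutes for them, which obey Euclidean estimates.

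\begin{proposition}[Higher derivatives]\label{PropDerivatives}
Let $f$ be a tame sequence of functions and let $t>0$.
There are tame sequences $U_k=U_k(f,t)$ of smooth tensor fields of rank $k$, with $U_0=P_tf$, so that
\begin{equation}\label{EqnDerivatives}
\nabla U_{k-1}\approx U_k,\qquad\|U_k\|_*\le(2k/t)^{k/2}\|f\|_*\qquad(k\ge1).
\end{equation}
Each $U_k$ is equivalent under $\approx$ to its symmetrization, and $\tr U_2\approx\triangle P_tf$.
\end{proposition}
\Pf The operators $D_\tau=\nabla P_\tau$ act on tame sequences modulo $\approx$.
There $P_\sigma D_\tau=D_{\sigma+\tau}=D_\tau P_\sigma$ by proposition \ref{PropCommute}, so a composition $D_{\tau_1}\cdots D_{\tau_k}$ depends only on $k$ and $\sum\tau_j$.
Set
\[
U_k\;=\;P_{t/2}\,(D_{t/2k})^kf\qquad(k\ge1).
\]
Both $\nabla U_{k-1}$ and $U_k$ represent the $k$-fold composition with total time $t$, and the norm bound follows from (\ref{IneqSpectral}).

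For symmetry, it suffices to show $\langle U_k,S\rangle\to0$ for each test sequence $S$ that is skew in two adjacent slots. We have
\[
\langle U_k,S\rangle\;=\;-\langle U_{k-1},\Div S\rangle+o(1),
\]
and $\Div S$ is bounded in $L^2$.
If the two slots do not include the first, then $\Div S$ is also skew in two slots, and we finish by induction on $k$.
If they are the first two, we integrate by parts once more and use the Ricci identity:
\[
\langle U_k,S\rangle\;=\;\langle\nabla^2U_{k-2},S\rangle+o(1)\;=\;\int\Rm*\,U_{k-2}*S+o(1).
\]
Replacing $U_{k-2}$ by a test sequence at $\|\cdot\|_*$-distance $\eta$ changes the last integral by at most $C\eta+o(1)$, by the $L^2$ bound in (\ref{EqnWeaklyFlat}).
After the replacement it tends to $0$, by the $L^1$ condition. This proves symmetry.

Finally, for a test sequence $S$ of functions,
\[
\langle\tr U_2,S\rangle=-\langle U_1,\nabla S\rangle+o(1)=\langle\triangle U_0,S\rangle+o(1),
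\]
and $\tr U_2-\triangle U_0$ is tame.
\qed

\section{The exponential map}\label{SectionExp}

Let $FM_i$ be the orthonormal frame bundle, with the measure $de$ determined by $m_i$ and the Haar probability measure on the fibers.
A frame $e:\RR^n\to T_yM_i$ gives a map
\[
E_e:\RR^n\to M_i,\qquad E_e(w)=\exp_y(ew).
\]
For a tensor field $U$ and $w\in\RR^n$, let $U^w(e)$ denote the components of $U$ at $E_e(w)$, in the frame obtained by parallel transport of $e$ along $s\mapsto E_e(sw)$.
The geodesic flow preserves Liouville measure, so
\begin{equation}\label{EqnLiouville}
\|U^w\|_{L^2(FM_i)}\;=\;\|U\|.
\end{equation}
This holds for all $w$, whatever the injectivity radius, which is why collapsing causes no difficulty.
Let $G_t$ be the heat kernel of $\RR^n$, and let $\partial^k$ denote the tensor of $k$th partial derivatives.

\begin{theorem}[Intertwining of heat flows]\label{ThmIntertwine}
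Let $f$ be a tame sequence of uniformly bounded functions, and let $U_k=U_k(f,t)$. For all $k\ge0$ and $R<\infty$,
\[
\int_{FM_i}\int_{|w|<R}\Big|U_k^w(e)-\big(\partial^kG_t*(f_i\circ E_e)\big)(w)\Big|^2\,dw\,de\;\to\;0.
\]
\end{theorem}
\Pf Let $\mathcal{L}$ be the Banach space of bounded sequences in $L^2(FM_i)$ modulo null sequences, normed by the limit superior.
We denote classes by square brackets, and treat tensor-valued functions componentwise.
If $\iota_w$ inserts $w$ into the first slot, then $\frac{d}{ds}U^{sw}=\iota_w(\nabla U)^{sw}$.
Repeated integration by parts in $s$ gives
\begin{align*}
U_k^w\;=\;&\sum_{j<J}\frac{\iota_w^jU_{k+j}^0}{j!}\;+\;\int_0^1\frac{(1-s)^{J-1}}{(J-1)!}\,\iota_w^JU_{k+J}^{sw}\,ds\\
&+\;\sum_{j<J}\int_0^1\frac{(1-s)^j}{j!}\,\iota_w^{j+1}\big(\nabla U_{k+j}-U_{k+j+1}\big)^{sw}\,ds.
\end{align*}
By (\ref{EqnDerivatives}) and (\ref{EqnLiouville}), the last sum vanishes in $\mathcal{L}$.
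The middle term has norm at most $|w|^J\|U_{k+J}\|_*/J!$, which tends to $0$ as $J\to\infty$ for every $w$. Thus
\[
[U_k^w]\;=\;\sum_{j=0}^\infty\frac{1}{j!}\,\iota_w^j[U_{k+j}^0]
\]
is a power series in $w$ with infinite radius of convergence.

Put $\Phi(w,t)=[(P_tf)^w]$.
The coefficients $[U_j^0]$ are symmetric, so termwise differentiation gives $\partial^k\Phi(w,t)=[U_k^w]$. In particular
\[
\sum_a\frac{\partial^2\Phi}{\partial w_a^2}\;=\;[(\tr U_2)^w]\;=\;[(\triangle P_tf)^w]\;=\;\frac{\partial\Phi}{\partial t},
\]
where the $t$-derivative exists in norm, uniformly in $w$, by (\ref{IneqSpectral}) and (\ref{EqnLiouville}).
Also $\|\Phi\|\le\|f\|_*$, and since $f$ is tame, (\ref{IneqSup}) shows that $\Phi(\cdot,t)\to\Phi(\cdot,0)$ uniformly as $t\to0$.
Composing $\Phi$ with any bounded linear functional therefore gives a bounded solution of the heat equation, continuous up to $t=0$. By uniqueness,
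\[
[U_k^w]\;=\;\int_{\RR^n}\partial^kG_t(w-z)\,[f^z]\,dz.
\]

We may take the brackets outside this integral.
Indeed $z\mapsto[f^z]$ is bounded and continuous, so given $\eta>0$ there is a measurable $\pi:\RR^n\to\RR^n$ with finitely many values and
\[
\int|\partial^kG_t(w-z)|\,\big\|[f^z]-[f^{\pi(z)}]\big\|\,dz\;<\;\eta.
\]
By the Minkowski and Fatou inequalities, the class of $\int\partial^kG_t(w-z)(f^z-f^{\pi(z)})\,dz$ also has norm at most $\eta$, while for $f^{\pi(z)}$ the integral is a finite sum.

This shows that for each fixed $w$ the integral over $FM_i$ in the statement tends to $0$.
It is bounded independently of $w$ and $i$, so dominated convergence finishes the proof.
\qed

\begin{corollary}\label{CorFrames}
Given countably many pairs $(f,t)$ as in theorem \ref{ThmIntertwine}, there are frames $e_i$ over $B(x_i,1)$ so that, with $E_i=E_{e_i}$,
\begin{equation}\label{EqnGoodFrames}
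U_k^w(e_i)-\big(\partial^kG_t*(f_i\circ E_i)\big)(w)\;\to\;0\qquad\text{in }L^2_{loc}(\RR^n)
\end{equation}
for each of these pairs and each $k$.
\end{corollary}
\Pf Enumerate the inner integrals of the theorem, over all pairs, all $k$, and all integers $R$, as $\epsilon_{i,1}(e),\epsilon_{i,2}(e),\dots$.
The frames over $B(x_i,1)$ have total measure $1$, and on them the mean of $\sum_j2^{-j}\min(1,\epsilon_{i,j})$ tends to $0$.
Choose $e_i$ where this sum does not exceed its mean.
\qed

\section{Euclidean quotients}\label{SectionQuotients}

Assume now that the weakly flat sequence converges to $X$. We will use two countable families of functions.

The family $\mathcal{F}=\{f^1,f^2,\dots\}$ consists of the functions $f=(\rho-d(y,\cdot))_+$, with $\rho>0$ rational and $y$ in a countable dense subset of $X$.
They separate points.
Each is the limit of a test sequence $f_i=(\rho-d(y_i,\cdot))_+$, where $y_i\to y$.

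For the second family, let $W_l$ be the collection of the fields $U_k(f^a,1)$ with $a,k\le l$.
It is a section of the bundle associated to an orthogonal representation $V_l$ of $O(n)$.
For $\xi$ in a countable dense subset of $V_l$ put
\[
q\;=\;\min\big(1,\dist(\,\cdot\,,O(n)\xi)\big)-\min(1,|\xi|).
\]
These functions on $V_l$ are invariant, bounded by $1$, and $1$-Lipschitz; they vanish at $0$ and separate orbits.
Composition with $q$ takes test sequences to test sequences and does not increase $L^2$ distances, so $q(W_l)$ is a tame sequence of functions on the $M_i$.
Let $\mathcal{Q}$ be the family of all these sequences.

Choose frames by corollary \ref{CorFrames}, for all members of $\mathcal{F}\cup\mathcal{Q}$ and all rational $t\in(0,1]$. From here on $t$ takes only these values.
By (\ref{IneqLip}) we can pass to a subsequence so that, for every $h\in\mathcal{F}\cup\mathcal{Q}$, the functions $P_th_i$ converge locally uniformly to a continuous function $h_t$ on $X$.

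\begin{lemma}[The limiting exponential map]\label{LemmaLimitMap}
Along a subsequence, $E_i$ converges almost everywhere to a continuous map $E:\RR^n\to X$.
If $h\in\mathcal{F}\cup\mathcal{Q}$ and $h_i\circ E_i\to F$ in $L^2_{loc}$, then
\begin{equation}\label{EqnLimitHeat}
h_t\circ E\;=\;G_t*F.
\end{equation}
In particular $f_t\circ E=G_t*(f\circ E)$ for $f\in\mathcal{F}$.
\end{lemma}
\Pf We can assume that $f_i\circ E_i$ converges weak-$*$ in $L^\infty$ for each $f\in\mathcal{F}$.
Then $G_t*(f_i\circ E_i)$ converges in $L^2_{loc}$, and by (\ref{EqnGoodFrames}) with $k=0$, so does $(P_tf_i)\circ E_i$, to the same limit.
By (\ref{IneqLip}) the latter function is uniformly within $C\sqrt t$ of $f_i\circ E_i$.
Thus $f_i\circ E_i$ is Cauchy in $L^2_{loc}$, and its limit $F$ satisfies $|G_t*F-F|\le C\sqrt t$ almost everywhere. So $F$ has a continuous representative.

Pass to a further subsequence, so that on a set $\Omega$ of full measure each $f_i\circ E_i$ converges to this representative.
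We have $d(x_i,E_i(w))\le1+|w|$, the space $X$ is proper, and $\mathcal{F}$ separates points.
Hence $E_i(w)$ has exactly one limit point $E(w)$ for each $w\in\Omega$.
For the same reasons $E(w_j)$ converges whenever $w_j\in\Omega$ converges in $\RR^n$, so $E$ extends continuously.
Equation (\ref{EqnLimitHeat}) is the limit of (\ref{EqnGoodFrames}); it holds everywhere because both sides are continuous.
\qed

\begin{lemma}[$E$ is a submetry]\label{LemmaSubmetry}
The map $E$ is onto, and $\dist(w,E^{-1}(y))=d(E(w),y)$ for all $w\in\RR^n$ and $y\in X$.
\end{lemma}
\Pf Let $f\in\mathcal{F}$, and let $B$ be the ball $\{f>0\}$.
At bounded distance from $x_i$, Bishop-Gromov comparison bounds the measure of a ball of radius $r\le1$ between $cr^n$ and $C$.
So integrating (\ref{IneqGaussian}) against $f_i$ and letting $i\to\infty$ gives
\[
c\,\exp\Big(-\frac{(d(z,B)+\epsilon)^2}{(4-\epsilon)t}\Big)\;\le\;f_t(z)\;\le\;C\,t^{-\frac n2}\exp\Big(-\frac{d(z,B)^2}{(4+\epsilon)t}\Big),
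\]
with positive constants independent of $t$. Thus $-4t\log f_t(z)\to d(z,B)^2$ as $t\to0$.

Since $f_t>0$, equation (\ref{EqnLimitHeat}) shows that $f\circ E$ is not identically zero.
It is bounded, continuous, and nonnegative, so $-4t\log\big(G_t*(f\circ E)\big)(w)$ tends to $\dist(w,E^{-1}(B))^2$. Therefore
\[
\dist(w,E^{-1}(B))\;=\;d(E(w),B).
\]
Now let $B$ run through balls containing $y$ whose radii tend to $0$.
The inclusion $E^{-1}(y)\subset E^{-1}(B)$ gives one inequality.
For the other, points of $E^{-1}(B)$ that almost minimize the distance to $w$ subconverge to a point of $E^{-1}(y)$.
\qed

\begin{lemma}[Fibers are orbits]\label{LemmaOrbits}
If $E(w)=E(w')$, there is a $\gamma\in\Isom(\RR^n)$ with $\gamma(w)=w'$ and $E\circ\gamma=E$.
\end{lemma}
\Pf Put $F^a=G_1*(f^a\circ E)$, and let $J_l:\RR^n\to V_l$ be the collection of derivatives $\partial^kF^a$ with $a,k\le l$.
By (\ref{EqnGoodFrames}), the maps $z\mapsto W_l^z(e_i)$ converge to $J_l$ in $L^2_{loc}$.
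So for $h=q(W_l)\in\mathcal{Q}$ we have $h_i\circ E_i\to q\circ J_l$, and (\ref{EqnLimitHeat}) reads
\[
G_t*(q\circ J_l)\;=\;h_t\circ E.
\]
The right side has the same value at $w$ and $w'$. Letting $t\to0$ gives $q(J_l(w))=q(J_l(w'))$.
As this holds for all our functions $q$, the set of $A\in O(n)$ with $A\cdot J_l(w)=J_l(w')$ is nonempty.
These sets are compact and decrease with $l$, so some $A$ lies in all of them.

Let $\gamma(z)=w'+A(z-w)$.
The real analytic functions $F^a\circ\gamma$ and $F^a$ have the same Taylor series at $w$, so they are equal.
Convolution with $G_1$ commutes with isometries, and is injective on bounded functions because the Fourier transform of $G_1$ has no zeros.
Thus $f^a\circ E\circ\gamma=f^a\circ E$ for every $a$, which means $E\circ\gamma=E$.
\qed

\noindent{\sl proof of theorem \ref{ThmRigidity}}\\
\indent The group $H=\{\gamma\in\Isom(\RR^n):E\circ\gamma=E\}$ is closed, and by lemma \ref{LemmaOrbits} its orbits are the fibers of $E$.
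By lemma \ref{LemmaSubmetry} the induced map $\RR^n/H\to X$ is an isometry.
\qed

\noindent{\sl proof of corollary \ref{CorClosed}}\\
\indent A sequence of counterexamples with $\delta\to0$ is weakly flat, so it subconverges to a compact quotient $\RR^n/H$.
That such a space is a flat orbifold is a form of the generalized Bieberbach theorem (cf. \cite{FY}); we include the argument.

Regard the Lie algebra of $H$ as a space of Killing fields $\zeta(z)=Az+a$, and let $V$ be the subspace of constant fields.
It is preserved by the linear parts of elements of $H$.
Given $u\in\RR^n$, cocompactness provides elements $\gamma_j(z)=B_jz+b_j$ of $H$ with $b_j-ju$ bounded, and along a subsequence $B_j\to B$.
Then $j^{-1}\gamma_j^*\zeta$ tends to the constant field $B^{-1}Au$. Hence $Au\in V$.
It follows that the tangent space to the orbit through $z$ is a subspace $V_0\supset V$ independent of $z$.
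Each orbit is then a closed submanifold whose components are cosets of $V_0$.
So $H$ acts on $\RR^n/V_0$ with discrete orbits, and therefore through a crystallographic group.
\qed

\section{Tangent cones}\label{SectionCones}

A quotient $\RR^n/H$ need not be a cone, so theorem \ref{ThmMain} takes one more step.
We use a monotone quantity whose stationary values are countable, a standard device for limit sets of dynamical systems (cf. \cite{Ben}).
Write $rY$ for the pointed space $Y$ with distances multiplied by $r$.

\begin{lemma}[Uniqueness]\label{LemmaUnique}
Let $Y$ be a pointed proper length space.
Assume the family $e^sY$ is precompact as $s\to+\infty$, and that each of its limits is isometric to some $\RR^n/H$, with some basepoint.
Then there is only one limit, and it has the form $(\RR^k/K,0)$ with $k\le n$ and $K\subset O(k)$ compact.
The same holds for $s\to-\infty$.
\end{lemma}
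\Pf Let $\mathcal{T}$ be the set of limits. It is compact, connected, and invariant under dilation.
Let $\mathcal{K}$ be the set of the spaces $(\RR^k/K,0)$.
It is countable, since $O(k)$ has only countably many conjugacy classes of closed subgroups.
A quotient $\RR^n/H$ has nonnegative curvature in the sense of Alexandrov \cite{BBI}, and by the slice theorem its tangent cone at any point belongs to $\mathcal{K}$.

For each finite array $a=(a_{jk})_{0\le j<k\le l}$ of rational numbers in $[0,2]$, and each pointed proper length space $N$, define
\[
\Theta_a(N)\;=\;\max\;\min_{j<k}\big(d(z_j,z_k)-a_{jk}\big).
\]
Here $z_0$ is the basepoint, and the maximum is over $z_1,\dots,z_l$ in the closed unit ball around it.
Enumerate the arrays and put $\Theta=\sum_\nu2^{-\nu}\Theta_{a(\nu)}$. This is continuous in the pointed Gromov-Hausdorff topology.

The numbers $\Theta_a$ determine the pointed unit ball.
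For if they agree on $N$ and $N'$, each finite subset of one ball has a noncontracting map into the other that preserves basepoints.
By compactness there are such maps defined on the whole balls, in both directions.
A noncontracting map of a compact metric space to itself is a surjective isometry \cite{BBI}, so both maps are isometries.

Now let $N\in\mathcal{T}$ and $0<\lambda<1$.
Join each point to the basepoint by a minimizing geodesic, and slide it along this geodesic to $\lambda$ times its original distance.
By triangle comparison, this multiplies mutual distances by at least $\lambda$.
So each $\Theta_a(e^sN)$ is nondecreasing in $s$.
If $\Theta(e^sN)$ is constant then so is each term, and every ball about the basepoint of $N$ is isometric to the corresponding ball in its tangent cone. In that case $N\in\mathcal{K}$.
For arbitrary $N\in\mathcal{T}$ this applies to any limit of $e^sN$ as $s\to\pm\infty$, so
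\begin{equation}\label{EqnStationary}
\lim_{s\to\pm\infty}\Theta(e^sN)\;\in\;\Theta(\mathcal{K}).
\end{equation}

We claim $\theta(s)=\Theta(e^sY)$ converges as $s\to+\infty$.
If not, choose $c\notin\Theta(\mathcal{K})$ with $\liminf\theta<c<\limsup\theta$.
By monotonicity, (\ref{EqnStationary}), and compactness, there is a $T>0$ so that $\Theta(e^TN)>c$ whenever $N\in\mathcal{T}$ and $\Theta(N)\ge c$.
Fix $\eta>0$. For all large $s$,
\[
\theta(s)\ge c\qquad\Longrightarrow\qquad\theta(s+T)\ge c\quad\text{and}\quad\theta\ge c-\eta\ \text{ on }[s,s+T],
\]
since otherwise a limit in $\mathcal{T}$ would contradict either the choice of $T$ or monotonicity.
Iterating from one large $s$ with $\theta(s)\ge c$ gives $\liminf\theta\ge c-\eta$, which is false for small $\eta$.

Thus $\Theta$ is constant on $\mathcal{T}$, and so $\mathcal{T}\subset\mathcal{K}$. A countable connected metric space is a point.
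For $s\to-\infty$, apply the same argument to $-\Theta(e^{-s}Y)$.
\qed

\noindent{\sl proof of theorem \ref{ThmMain}}\\
\indent We locate the good points by a density argument, as in \cite{CCT}.
After passing to a subsequence, the measures $|\Rm|^pm_i$ and $|\Rm|\,m_i$ converge weakly on $B(x,2)$.
Call the first limit $\mu$. By H\"older's inequality the second has the form $h\,m$, with $h\in L^p(m)$.
For a finite Borel measure $\sigma$ put
\[
\overline{D}\sigma(y)\;=\;\limsup_{r\to0}\;r^{2p}\,\frac{\sigma(B(y,r))}{m(B(y,r))}.
\]
If $\overline{D}\sigma>t$ on a Borel set $A\subset B(x,1)$, then the Vitali covering lemma, volume doubling, and outer regularity of $\sigma$ give
\begin{equation}\label{IneqDensity}
\mathcal{H}_{-2p}(A)\;\le\;C\,t^{-1}\sigma(A).
\end{equation}
So the set where $\overline{D}\mu=\infty$ is $\mathcal{H}_{-2p}$-null.
For $t>0$, the set where $\overline{D}(h^pm)>t$ has finite $\mathcal{H}_{-2p}$-measure. It is therefore $m$-null, and (\ref{IneqDensity}) then shows it is $\mathcal{H}_{-2p}$-null.
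Hence
\[
Z\;=\;\{y\in B(x,1)\;:\;\overline{D}\mu(y)=\infty\ \text{ or }\ \overline{D}(h^pm)(y)>0\}
\]
has $\mathcal{H}_{-2p}(Z)=0$.
The last sentence of the theorem follows, because $m(B(y,r))\ge c(n)r^n$ for $y\in B(x,2)$ and $r\le1$.

Let $y\in B(x,1)\setminus Z$. For each fixed $R$, doubling and H\"older's inequality give
\[
r^{2p}\,\frac{\mu(B(y,Rr))}{m(B(y,r))}=O(1),\qquad\frac{r^2}{m(B(y,r))}\int_{B(y,Rr)}h\,dm=o(1)\qquad\text{as }r\to0.
\]
Consider a tangent cone $\lim r_j^{-1}(X,y)$, and choose points $y_i\to y$.
If $i(j)\to\infty$ fast enough, the manifolds $r_j^{-1}(M_{i(j)},y_{i(j)})$ converge to this cone and inherit both estimates.
That is, with respect to their own normalized measures, their curvature is bounded in $L^p$ and tends to $0$ in $L^1$ on balls of any fixed radius.
Since $p\ge2$, the sequence is weakly flat.
By theorem \ref{ThmRigidity} every tangent cone at $y$ has the form $\RR^n/H$, and lemma \ref{LemmaUnique} finishes the proof.
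\qed

\noindent{\sl proof of theorem \ref{ThmInfinity}}\\
\indent By volume comparison, $r_j^{-1}(M,x)$ is weakly flat whenever $r_j\to\infty$, so theorem \ref{ThmRigidity} and lemma \ref{LemmaUnique} apply.

Suppose $\int_M|\Rm|^2<\infty$ and $\Vol B(x,r)\ge cr^4$ for large $r$. The first assumption is then clear. For the second, fix $R$ and write
\[
\frac{r^2}{\Vol B(x,r)}\int_{B(x,r)}|\Rm|\;\le\;\frac{1}{cr^2}\int_{B(x,R)}|\Rm|\;+\;\Big(\frac1c\int_{M\setminus B(x,R)}|\Rm|^2\Big)^{\frac12}.
\]
Let $r\to\infty$, and then $R\to\infty$.
\qed

\end{document}
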